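\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\gL}{\Lambda}
\newcommand{\ra}{\rightarrow}
\newcommand{\pf}{\noindent Proof: \ }
\newcommand{\epf}{\hfill$\square$\vspace{.15in}}
\newcommand{\Avr}{\frac{1}{N}\sum_{n=1}^{N}}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{pro}[lma]{Proposition}
\newtheorem{rmr}[lma]{Remark}
\newtheorem{ntt}{Notation}

\begin{document}

\title{A Weyl Criterion for Non Conventional Ergodic Averages}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that integer sequences which are jointly ergodic for rotations are
jointly ergodic for all ergodic systems. This removes the seminorm hypothesis
from the criterion of Frantzikinakis. The result also holds for $\Z^d$ actions.
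\end{abstract}

\section{Introduction}
Sequences $a_1,\ldots,a_\ell$ are {\em jointly ergodic} for a system
$(X,\mu,T)$ if the averages
\begin{equation}\label{e:avr}
 \Avr \prod_{j=1}^{\ell} f_j(T^{a_j(n)}x)
\end{equation}
converge in $L^2$ to $\prod_j\int f_j\,d\mu$ for all bounded $f_j$. If this is
to hold in every ergodic system, then the rotations force
\begin{equation}\label{e:weyl}
 \lim_{N\ra\infty}\Avr e\bigl(a_1(n)\cdot t_1+\cdots+a_\ell(n)\cdot t_\ell\bigr)=0
\end{equation}
for all frequencies $(t_1,\ldots,t_\ell)\ne0$, where $e(t)=e^{2\pi it}$. For
$\ell=1$ the spectral theorem gives the converse. Our subject is the converse
for $\ell\ge2$.

The usual treatment of (\ref{e:avr}) has two stages. Repeated differencing, as
in \cite{F77}, \cite{Be}, bounds the average by a seminorm of Host and Kra
\cite{HK}, and this reduces the problem to nilsystems. One then identifies the
orbit of the diagonal in a power of the nilsystem, as Ziegler \cite{Z} did for
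$a_j(n)=jn$. Frantzikinakis \cite{Fr} showed that for joint ergodicity the
second stage may be replaced by (\ref{e:weyl}); see \cite{FK} and the survey
\cite{Ku} for later work. The first stage remained, and it requires sequences
which become simpler when differenced. Whether (\ref{e:weyl}) alone suffices was
left open (see Problem 1 of \cite{Fr}, and the remarks following the main
theorem there). It does for special classes of transformations: nilsystems
\cite{Fr}, weakly mixing ones with singular spectrum (by Host \cite{Ho}), and
mixing ones (by the recent solution of Rokhlin's problem \cite{OA}).

\subsection{Statement of Result}
A {\em system} is a measure preserving action $(T^n)_{n\in\Z^d}$ on a standard
probability space. Sequences take values in $\Z^d$, and frequencies and
eigenvalues lie in $\T^d=\R^d/\Z^d$. The criterion of \cite{Fr} is the following.

\begin{thm}(Frantzikinakis)
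Let $d=1$ and let $X$ be ergodic. Then $a_1,\ldots,a_\ell$ are jointly ergodic
for $X$ if and only if
\begin{enumerate}
\item (\ref{e:weyl}) holds for all eigenvalues $t_j$ of $X$, not all zero, and
\item for some $s$, the averages (\ref{e:avr}) tend to zero whenever the $s$-th
Host--Kra seminorm of some $f_m$ vanishes and $f_{m+1},\ldots,f_\ell$ are
eigenfunctions.
\end{enumerate}
\end{thm}
We show that the second condition is automatic once the first is assumed at all
frequencies. Nothing is assumed about the growth or regularity of the sequences.

\begin{thm}\label{main}
Sequences $a_1,\ldots,a_\ell$ in $\Z^d$ are jointly ergodic for every ergodic
system if and only if (\ref{e:weyl}) holds for all $t_1,\ldots,t_\ell\in\T^d$,
not all zero.
\end{thm}
By ergodic decomposition and Jensen's inequality, such sequences satisfy
\[
 \lim_{N\ra\infty}\Avr\mu(A\cap T^{-a_1(n)}A\cap\cdots\cap T^{-a_\ell(n)}A)
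 \ge\mu(A)^{\ell+1}
\]
in every system. Theorem \ref{main} follows from a statement about a fixed
system. Call a sequence $a$ {\em admissible} if for some integer $r\ge1$
\[
 \sum_{t\in\T^d}\ \limsup_{N\ra\infty}\Bigl|\Avr e(a(n)\cdot t)\Bigr|^r<\infty .
\]
This holds when only the term $t=0$ survives. For $d=1$ it also holds for non
constant integer polynomials, by the estimates of Weyl and Hua.

\begin{thm}\label{fixed}
Suppose all $a_j$ and all $a_i-a_j$ $(i\ne j)$ are admissible, and let $X$ be
ergodic.
\begin{enumerate}
\item The averages (\ref{e:avr}) tend to zero in $L^2$ if some $f_j$ is
orthogonal to the maximal distal factor of $X$.
\item The sequences are jointly ergodic for $X$ if and only if (\ref{e:weyl})
holds for all eigenvalues $t_j$ of $X$, not all zero.
\end{enumerate}
\end{thm}

The proof has some resemblance to that of \cite{Z}. There the orbit of the diagonal, on
which the last coordinate is a function of the others, is made into a
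homogeneous system. Its ergodicity is tested on characters, and unique
ergodicity gives the limit. We also treat the limit of the orbit of the diagonal
as a system. Over the distal factor, there is a similar passage from ergodicity to unique
ergodicity. Above that factor no group is given, and most of
the work goes into finding one. We show that any dependence among the
coordinates can be refined until one coordinate is a function of the others,
that this produces a group of characters, and that the relations among these
characters contradict the equidistribution of the differences.

Averages with a different commuting transformation $T_j$ for each $a_j$ are not
covered. Two other extensions are false.

\begin{rmr}\rm
$\Z^d$ cannot be replaced by an arbitrary countable abelian group. The group
$\overline{\F}_2^{\,\times}$ acts ergodically on the dual of the additive group
$\overline{\F}_2$. The pairs $(a,1+a)$, $a\in\F_{2^{N!}}\setminus\{0,1\}$,
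satisfy the analogue of (\ref{e:weyl}), by the bound for Jacobi sums. Yet
$T^a\chi\cdot T^{1+a}\chi=\chi$ for every character $\chi$.
\end{rmr}

\begin{rmr}\rm
Unlike in \cite{Z}, the convergence need not be pointwise, even for continuous
functions on a nilsystem (this was asked in \cite{Fr}). Let
$T(x,y)=(x+2\alpha,y+x+\alpha)$ with $\alpha$ irrational, and $f=e(y)$, so that
$T^af=e(y+ax+a^2\alpha)$. Put
$S_{L,u}=\{1\le a\le L:\|a^2\alpha+au\|<1/20\}$. By Weyl's estimate, for
$t\ne0$ the mean of $e(at)$ on $S_{L,u}$ tends to zero uniformly in $u$. But the
mean of $T^af(x,y)$ on $S_{L,u}$ has modulus above $1/2$ when
$\|x-u\|\le1/(20L)$. List the sets $S_{L,u}$, $u\in\frac1{20L}\Z/\Z$, in order
of $L$, repeating each sufficiently often. The resulting sequence satisfies
(\ref{e:weyl}), and the averages of $f$ tend to zero at no point.
\end{rmr}

\subsection{Acknowledgment}
Sated extensions are due to Austin \cite{Au}. Their use, together with square
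arrays of limit joinings, to extract an abelian group of unimodular functions
from a failure of multiple mixing appears in \cite{OA}, the closest earlier
work. Sections \ref{s:sated} and \ref{s:group} prove a relative statement of
that kind, and Lemma \ref{L:square} has a counterpart there. No result of
\cite{OA} is used. The conclusion of \cite{OA} rests on mixing and on $d=1$; it
fails for $d=2$ \cite{Led} and for relative mixing \cite{Ru}, and we need a
different ending. Lemma \ref{L:commute} and the commutator argument in
Proposition \ref{P:alg} are classical devices from the theories of multilinear
forms and of quasigroups. Relative unique ergodicity goes back to Furstenberg
\cite{F61}, and was used for multiple averages on distal towers in \cite{HSY}.
The treatment of tight cocycles is in the spirit of \cite{MS}, and the passage
to a linear equation over a field follows \cite{SW}.

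\section{Proof of Theorem \ref{main}}

Factors are identified with invariant $\sigma$-algebras. We write $E_A$ for the
conditional expectation on $A$, $A\perp_CA'$ for independence over $C$, and
$X_b$ for the fibre of $X\ra B$ over $b$, with its measure. An extension
$X\ra B$ is {\em weakly mixing} if every invariant function on $X\times_BX$
comes from $B$. It is {\em distal} if it is a tower of compact extensions and
inverse limits. We use the following facts, which do not require ergodicity
(\cite{F77}, \cite{Zi}, \cite[Chapter 3]{KL}).
\begin{itemize}
\item[(W)] Weak mixing passes to intermediate factors, relative products,
increasing joins, and base changes $X\times_BC\ra C$. A weakly mixing extension
adds no eigenfunctions.
\item[(D)] Distality passes to compositions, to countable joins, and from
$A\ra B$ to $A\vee C\ra B\vee C$.
\item[(FZ)] Every extension $X\ra B$ has a largest distal intermediate factor,
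the {\em distal closure} of $B$, and $X$ is weakly mixing over it. Inside any
system, a weakly mixing and a distal extension of $B$ are independent over $B$.
\end{itemize}

A {\em scheme} is a sequence of finitely supported probability measures $\nu_N$
on tuples $\bn=(n_0,\ldots,n_k)\in(\Z^d)^{k+1}$ such that the function
\[
 \delta(t)=\max_{i\ne j}\ \limsup_{N\ra\infty}
 \Bigl|\int e((n_i-n_j)\cdot t)\,d\nu_N(\bn)\Bigr|
\]
satisfies $\sum_t\delta(t)^r<\infty$ for some integer $r\ge1$. The set
$\Sigma=\{\delta>0\}$ is then countable. For a unitary representation $U$ of
$\Z^d$ and $i\ne j$, dominated convergence gives
\begin{equation}\label{e:spec}
 \int\langle U^{n_i-n_j}u,v\rangle\,d\nu_N\ra0
\end{equation}
whenever the spectral measure of $u$ has no atom in $\Sigma$.

\begin{pro}\label{P:mix}
Let $\nu_N$ be a scheme, $X$ ergodic, and $X\ra B$ weakly mixing. Then for
$f_0,\ldots,f_k\in L^\infty(X)$
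\[
 \int\Bigl\|E_B\Bigl(\prod_jT^{n_j}f_j\Bigr)-\prod_jT^{n_j}E_Bf_j\Bigr\|_2^2
 \,d\nu_N(\bn)\ra0 .
\]
\end{pro}

We first deduce Theorem \ref{fixed}. Let $k+1=2\ell$, and let $\nu_N$ be the
distribution of
\[
 (a_1(n),\ldots,a_\ell(n),a_1(n'),\ldots,a_\ell(n')),\qquad 1\le n,n'\le N.
\]
This is a scheme. Let $\lambda_N$ be the distribution of
$(T^{n_0}x,\ldots,T^{n_k}x)$ under $\nu_N\times\mu$. The squared norm of
(\ref{e:avr}) is the $\lambda_N$ integral of
$f_1\otimes\cdots\otimes f_\ell\otimes\bar f_1\otimes\cdots\otimes\bar f_\ell$.
Thus Proposition \ref{P:mix}, with $B$ the maximal distal factor, gives part 1.

In part 2, necessity is seen by taking eigenfunctions for the $f_j$. For
sufficiency we show that every joining $\lambda$ which is a limit point of
$\lambda_N$ equals $\mu^{k+1}$. Then (\ref{e:avr}) tends to zero whenever some
$f_j$ has mean zero, which is enough by multilinearity. By (\ref{e:weyl}),
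$\lambda$ is the product measure on $Z^{k+1}$, where $Z$ is the Kronecker
factor. Suppose it is the product measure on $Y^{k+1}$, $Y\supset Z$, and let
$Y'=Y\times G/H$ be a compact extension of $Y$ in $X$. Convolve the fibre
measures of $\lambda$ on $(G/H)^{k+1}$ with a continuous central probability
density on $G^{k+1}$. The result is invariant under the diagonal action, and
absolutely continuous with respect to the product measure. Its density is an
invariant function, so it is $Z^{k+1}$ measurable, and therefore equal to $1$.
Using an approximate identity, we see that $\lambda$ is the product measure on
$(Y')^{k+1}$. This property passes to inverse limits, so it holds for the maximal
distal factor, and then for $X$ by Proposition \ref{P:mix}.

If (\ref{e:weyl}) holds at all nonzero frequencies then $a_j$ and $a_i-a_j$ are
admissible. Also, any $t_1,\ldots,t_\ell$ are eigenvalues of an ergodic
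rotation. So Theorem \ref{main} follows, and it remains to prove Proposition
\ref{P:mix}.

\subsection{The limit as a system}
We use induction on $k$. For $k=1$ we may assume $E_Bf_0=0$. The squared norm is
then the integral of $T^{n_0-n_1}(f_0\otimes\bar f_0)\cdot(f_1\otimes\bar f_1)$
over $X\times_BX$. By (W), $f_0\otimes\bar f_0$ is orthogonal to all
eigenfunctions, and (\ref{e:spec}) applies. From now on $k\ge2$, and the
proposition is known for shorter schemes.

\begin{ntt}\rm
A {\em pair} $(X,B)$ is an ergodic system $X$ which is weakly mixing over its
factor $B$. A pair $(Y,C)$ {\em extends} $(X,B)$ if $X\subset Y$, $B\subset C$
and $X\perp_BC$.
\end{ntt}
Extension is transitive. By (W) and (FZ) we have:
\begin{itemize}
\item[(E)] If $Y\supset X$ is ergodic, $C'\supset B$ is a factor of $Y$ with
$X\perp_BC'$, and $C$ is the distal closure of $C'$, then $(Y,C)$ extends $(X,B)$.
\end{itemize}

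Suppose the proposition fails. Choose a free ultrafilter along which the limit
is nonzero, and let $m$ be the corresponding limit of the $\nu_N$, a mean on
bounded functions of $\bn$.

\begin{ntt}\rm
The bounded families $(F_{\bn})$ in $L^\infty(X)$ form a commutative
$C^*$-algebra with the state $m(\int F_{\bn})$. Let $X^*$ be the resulting
probability space, with $\Z^d$ acting termwise. For $f\in L^\infty(X)$ put
$f^{[j]}=(T^{n_j}f)_{\bn}$. This embeds $X$ as a factor $X^{[j]}$ of $X^*$.
\end{ntt}
The space $X^*$ is not separable. Disintegrations will be taken only on its
separable factors, which are systems. If $A$ is a factor of $X$ then $E_{A^*}$ is
computed termwise, so $A\perp_CA'$ implies $A^*\perp_{C^*}A'^*$. By induction,
for every pair any $k$ of the factors $X^{[0]},\ldots,X^{[k]}$ are independent
over $B^*$. Call the pair {\em bad} if all $k+1$ are not. Our assumption is that
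a bad pair exists.

Consider the separable factors of $X^*$ which are distal over some separable
factor of $B^*$. By (D) this class is closed under countable joins and distal
extensions. Let $B^\sharp\supset B^*$ be its join, and set
\[
 \gL(f_0,\ldots,f_k)=E_{B^\sharp}\bigl(f_0^{[0]}\cdots f_k^{[k]}\bigr).
\]
One of the entries may be taken in $L^2$. Let $D$ be any member of the class
which contains all $B^{[j]}$ and all values of $\gL$, and put
$\hat X=D\vee X^{[0]}\vee\cdots\vee X^{[k]}$. Then $\hat X\perp_DB^\sharp$.

\begin{lma}\label{L:basic}
\begin{enumerate}
\item $\hat X\ra D$ is weakly mixing.
\item $E_{B^\sharp}f^{[j]}=(E_Bf)^{[j]}$, and any $k$ of the $X^{[j]}$ are
independent over $B^\sharp$. All $k+1$ are, if and only if the pair is not bad.
\item If $(Y,C)$ extends $(X,B)$ then $\hat X\perp_DC^\sharp$. In particular
$\gL$ does not change under extension.
\item If $A,A'$ are intermediate factors of $(X,B)$ and $A\perp_BA'$, then for
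$f_j\in L^\infty(A)$, $f'_j\in L^\infty(A')$
\[
 \gL(f_0f'_0,\ldots,f_kf'_k)=\gL(f_0,\ldots,f_k)\,\gL(f'_0,\ldots,f'_k).
\]
\end{enumerate}
\end{lma}
\pf
1. The distal closure of $D$ in $\hat X$ lies in $B^\sharp$, so it equals $D$.

2. Suppose some of the $X^{[j]}$ are independent over $B^*$. Over any separable
factor of $B^*$ containing the $B^{[j]}$ they generate a weakly mixing
extension. By (FZ) their conditional law given $B^\sharp$ is their conditional
law given $B^*$. This gives all the assertions.

3. From $\hat X\perp_DB^\sharp$ and $X^*\perp_{B^*}C^*$ we get
$\hat X\perp_DC^*$. So $\hat X\vee C'\ra D\vee C'$ is weakly mixing for each
separable $C'\subset C^*$. Apply (D) and (FZ).

4. Let $C$ be the distal closure of $A'$. By (E), $(X,C)$ extends $(A,B)$, so
$E_{C^\sharp}\prod f_j^{[j]}=\gL(f_0,\ldots,f_k)$ by part 3. The
$(f'_j)^{[j]}$ are $C^\sharp$ measurable. Multiply by them and project on
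$B^\sharp$.
\epf

Let $D_\omega$, $\omega\in\Omega$, be the ergodic components of $D$. For a.e.
$\omega$, $(\hat X_\omega,D_\omega)$ is a pair. It extends $k+1$ copies of
$(X,B)$, and any $k$ of these are independent over $D_\omega$. We call it a
{\em derived pair}. The construction above can be applied to it in turn.

\subsection{Sated pairs}\label{s:sated}
For a pair $(X,B)$ and $f\in L^2(X)$, let $P_jf$ be the conditional expectation
of $f^{[j]}$ on $B^\sharp\vee\bigvee_{i\ne j}X^{[i]}$. This $\sigma$-algebra
grows under extension. The pair is {\em sated} if no extension changes any
$P_jf$, or equivalently, increases any $\|P_jf\|_2$.

Every pair has a sated extension. Indeed, build a chain of extensions, at the
$q$-th step bringing one of the norms $\|P_jf\|_2$ within $1/q$ of its supremum
over all further extensions. Arrange that each $j$, and each $f$ in a countable
dense subset of each stage, is treated infinitely often. By (W) the inverse
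limit is a pair. It extends every stage, and so does any extension of it, so it
is sated. An extension of a bad pair is bad, by Lemma \ref{L:basic}.

\begin{ntt}\rm
An intermediate factor $A$ of a pair $(Y,C)$ is {\em balanced} if, for all $j$
and all $f\in L^2(A)$, $P_jf$ is measurable for
$C^\sharp\vee\bigvee_{i\ne j}A^{[i]}$.
\end{ntt}
As the $Y^{[i]}$, $i\ne j$, are independent over $C^\sharp$, this says that for
all $j$
\[
 \gL(F_0,\ldots,E_AF_j,\ldots,F_k)=\gL(E_AF_0,\ldots,E_AF_k).
\]
Since $E_A^2=E_A$, it is the same to say that {\em $E_A$ can be moved from any
slot of $\gL$ to any other}.

\begin{lma}\label{L:product}
Let $(Y,C)$ extend finitely many sated pairs $(X_s,B_s)$, with the $X_s$
independent over $C$. Then for $g\in L^\infty(C)$, $f_s\in L^\infty(X_s)$,
\begin{equation}\label{e:product}
 P_j\Bigl(g\prod_sf_s\Bigr)=g^{[j]}\prod_sP_jf_s .
\end{equation}
Hence $C\vee\bigvee_sX_s$ is balanced, and $(C\vee X_s,C)$ is sated.
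\end{lma}
\pf
Write $f_s^{[j]}=P_jf_s+v_s$. By satedness both terms are $X_s^*$ measurable.
Let $C_s$ be the distal closure of $C\vee\bigvee_{t\ne s}X_t$. By (E),
$(Y,C_s)$ extends $(X_s,B_s)$, so $v_s$ is orthogonal to
$C_s^\sharp\vee\bigvee_{i\ne j}Y^{[i]}$. This $\sigma$-algebra contains
$C^\sharp$ and all $X_t^*$, $t\ne s$. Hence in the expansion of
$g^{[j]}\prod(P_jf_s+v_s)$, every term containing some $v_s$ has projection
zero. This proves (\ref{e:product}), and with it balancedness. For the last
assertion, apply (\ref{e:product}) with one factor in any extension of
$(C\vee X_s,C)$.
\epf

\begin{lma}\label{L:sub}
If $(U,C)$ is sated and $K\subset U$ is balanced, then $(K,C)$ is sated.
\end{lma}
\pf
Let $(Y,C')$ extend $(K,C)$. In $Y\times_KU$ we have $U\perp_CC'$, so $Y$ and
$U\vee C'$ are ergodic factors. A typical ergodic component therefore contains
both, and by (E) it gives a pair extending both $(Y,C')$ and $(U,C)$. For
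$f\in L^2(K)$, $P_jf$ is the same in this pair as in $U$. It is the same in $U$
as in $K$, by balancedness and Lemma \ref{L:basic}(3). The $\sigma$-algebra for
$(Y,C')$ lies between those for $(K,C)$ and for the large pair, so it gives the
same projection.
\epf

\begin{ntt}\rm
For a pair $(Y,C)$, $\cN_j\subset L^2(Y)$ is the kernel of $P_j$, and
$H_j=\cN_j^\perp$.
\end{ntt}
Thus $F\in\cN_j$ if and only if $\gL$ vanishes whenever $F$ is in slot $j$. Both
spaces are invariant, and $L^2(C)\subset H_j$.

\begin{lma}\label{L:commute}
If $A,A'$ are balanced, then $E_A,E_{A'}$ preserve $H_j$ and commute on it.
\end{lma}
\pf
Moving $E_A$ to another slot shows that it preserves $\cN_j$, and so $H_j$. As
$k\ge2$ there are two further slots $i,i'$. Whether slot $j$ holds $E_AE_{A'}F$
or $E_{A'}E_AF$, we can move $E_A$ to $i$ and $E_{A'}$ to $i'$, with the same
result. So the commutator has range in $\cN_j$.
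\epf

\subsection{The group}\label{s:group}
We now make one coordinate a function of the others.

\begin{pro}\label{P:latin}
There is a pair $(Y,C)$ with intermediate factors $K,K',W$, pairwise independent
over $C$, such that
\[
 K\vee W=K'\vee W .
\]
Moreover $K$ is balanced, it is generated by the spaces $H_j\cap L^2(K)$, and
$(K,C)$ is sated and bad.
\end{pro}
\pf
Take a sated bad pair $(X,B)$. If $H_0=L^2(B)$, then $f_0$ can be replaced by
$E_Bf_0$ in $\gL$, and the pair is not bad. So there is $0\ne f\in H_0$ with
$E_Bf=0$. For a derived pair $(Y,C)$, with copies $X_0,\ldots,X_k$ of $X$, put
\[
 U_s=C\vee X_s,\qquad W=U_2\vee\cdots\vee U_k,
\]
and regard $f$ as a function on $X_0$. Since $P_0f\ne0$, we can choose $(Y,C)$
so that $E_{U_1\vee W}f\ne0$. From here on $H_j,\cN_j$ refer to $(Y,C)$. We
still have $f\in H_0$. Indeed $E_{X_0^*}F^{[0]}=(E_{X_0}F)^{[0]}$, so $E_{X_0}$
maps $\cN_0$ into the corresponding kernel for $(X,B)$.

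By Lemma \ref{L:product} the factors $U_0$, $U_1$, $U_0\vee W$, $U_1\vee W$ are
balanced. Set
\[
 V_j=H_j\cap L^2(U_0)\cap L^2(U_1\vee W),\quad
 V'_j=H_j\cap L^2(U_1)\cap L^2(U_0\vee W).
\]
Let $K$ be the factor generated by all $V_j$, and $K'$ the factor generated by
all $V'_j$. Pairwise independence follows from $K\subset U_0$, $K'\subset U_1$.
By Lemma \ref{L:commute}, $E_{U_0}E_{U_1\vee W}$ acts on $H_j$ as the projection
on $V_j$. Hence it agrees with $E_K$ on $H_j$. Both operators preserve $\cN_j$,
so they agree in every slot of $\gL$, and $K$ is balanced. By Lemmas
\ref{L:product} and \ref{L:sub}, $(K,C)$ is sated. The function $E_{U_1\vee W}f$
is a nonzero element of $V_0$ orthogonal to $L^2(C)$. With it in slot $0$, $\gL$
is nonzero for some choice of the other entries, and these may be projected on
$K$. So $(K,C)$ is bad.

It remains to show $V_j\subset L^2(K'\vee W)$; the other inclusion is symmetric.
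Let $g\in V_j$, $w\in L^\infty(W)$ and $h=E_{U_1}(g\bar w)$. If
$F\in\cN_j\cap L^2(U_1)$, then (\ref{e:product}) and continuity give
$P_j(Fw)=P_jF\cdot P_jw=0$. So $\langle h,F\rangle=\langle g,Fw\rangle=0$. As
$E_{U_1}$ preserves $\cN_j$, this shows $h\in H_j$. By Lemma \ref{L:commute},
$h'=h-E_{U_0\vee W}h$ lies in $L^2(U_1)$. It is orthogonal to $L^2(U_0\vee W)$,
which contains $g\bar w$, so
\[
 \|h'\|^2=\langle h,h'\rangle=\langle g\bar w,h'\rangle=0 .
\]
Thus $h\in V'_j$ for every $w$. Since $g\in L^2(U_1\vee W)$ and $U_1\perp_CW$,
we conclude $g\in L^2(K'\vee W)$.
\epf

\begin{ntt}\rm
A pair $(K,B)$ is {\em algebraic} if there are functions $\chi_\xi$ of modulus
$1$ on $K$, indexed by a countable set $I\ni0$, with $\chi_0=1$ and the following
properties. On a.e. fibre $K_b$ they form an orthonormal basis. Modulo constants
this basis is a group $M_b$, and $T^n$ carries $M_b$ onto $M_{T^nb}$. We regard
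$M_b$ as the set $I$ with an additive group law depending on $b$.
\end{ntt}

\begin{pro}\label{P:alg}
The pair $(K,C)$ of Proposition \ref{P:latin} is algebraic.
\end{pro}
\pf
For a.e. $w\in W_c$, the equality $K\vee W=K'\vee W$ gives an isomorphism of
measure spaces $q_w:K_c\ra K'_c$. Let $\rho_c$ be the distribution of
$q_{w'}^{-1}q_w$, for independent $w,w'$, in the Polish group of automorphisms
of $K_c$. Let $G_c$ be the group generated by its support. If $x,w,w'$ are
independent, then $x'=q_wx$ is independent of $x$, because $K\perp_CK'$. For
the same reason $q_{w'}^{-1}x'$ is independent of $(x,x')$. Thus
\begin{equation}\label{e:trans}
 \int F\circ g\,d\rho_c(g)=\int_{K_c}F,\qquad F\in L^2(K_c).
\end{equation}

We show that $G_c$ is abelian. Form $\hat Y\ra D$, and fix a typical point of
$D$, lying over $c_0,\ldots,c_k\in C$. Let $\lambda,\lambda',\lambda^W$ be the
images of its fibre measure on $\prod K_{c_i}$, $\prod K'_{c_i}$,
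$\prod W_{c_i}$. By Lemma \ref{L:basic}(4), the $W$ coordinates are jointly
independent of the $K$ coordinates, and also of the $K'$ coordinates. So for
$\lambda^W$ a.e. $(w_i)$, the map $\prod q_{w_i}$ sends $\lambda$ to $\lambda'$.
Fix $i\ne j$, and resample $w_i,w_j$ conditionally on the other $k-1$
coordinates. Those are independent of $w_j$, so the old and new values of $w_j$
are independent. Hence for $\rho_{c_j}$ a.e. $g$ there is a symmetry of
$\lambda$ which is $g$ in slot $j$, some automorphism in slot $i$, and the
identity elsewhere. Do the same for $g'$ with a slot $i'\ne i,j$, and take the
commutator. We find that for a.e. $(g,g')$ the map $[g,g']$, acting in slot $j$
alone, preserves $\lambda$.

Define $\Psi$ on $L^2(K)$ fibrewise by
$\Psi F=\iint F\circ[g,g']\,d\rho_c\,d\rho_c$. Then $\gL$ vanishes when
$\Psi F-F$ is in slot $j$ and the other entries are $K$ measurable. As $K$ is
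balanced, $\Psi F-F\in\cN_j$. For $F\in H_j\cap L^2(K)$ this gives
$\langle\Psi F,F\rangle=\|F\|^2$, so a.e. commutator fixes $F$. These functions
generate $K$. Hence a.e. commutator is trivial, and by continuity $G_c$ is
abelian.

For an open set $O$ with $\rho_c(O)>0$, the operator
$F\mapsto\rho_c(O)^{-1}\int_OF\circ g\,d\rho_c$ has a bounded kernel, by
(\ref{e:trans}). These operators are compact and normal, and commute with $G_c$.
As $O$ shrinks to a point of the support they converge strongly to a unitary,
so they have no common null vector. Therefore $G_c$ has discrete spectrum. It is
ergodic by (\ref{e:trans}). So its eigenfunctions have constant modulus and
simple eigenvalues, and modulo constants they form a group and an orthonormal
basis. The construction commutes with $T^n$. The eigenlines are the unit vectors
$\chi$, up to phase, with $\int|\langle\chi\circ g,\chi\rangle|\,d\rho_c=1$. They
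form a Borel set with countable sections over $C$, of constant cardinality by
ergodicity, and the Lusin--Novikov theorem enumerates them measurably.
\epf

\subsection{Relations among characters}
We change notation. From now on $(K,B)$ is a sated bad algebraic pair, and $D$,
$\Omega$ belong to it.

\begin{lma}\label{L:01}
$|\gL(\chi_{\xi_0},\ldots,\chi_{\xi_k})|$ is $B^*$ measurable and takes only the
values $0,1$.
\end{lma}
\pf
The pair $(K\times_BK\times_BK,B)$ contains a fourth copy of $K$. Indeed the
$L^\infty(B)$ linear map $\chi_\xi\mapsto\chi_\xi\otimes\bar\chi_\xi\otimes\chi_\xi$
respects products, conjugates, integrals and the action. The values
$\gL_1,\ldots,\gL_4$ of our expression in the four copies have the same
distribution, and $\gL_4=\gL_1\bar\gL_2\gL_3$ by Lemma \ref{L:basic}(4). All
have modulus at most $1$. So the four moduli coincide, and equal $0$ or $1$.
Finally $\gL_1$ and $\gL_2$ are independent over $B^*$.
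\epf

\begin{ntt}\rm
$R\subset I^{k+1}$ is the random set, defined on $B^*$, of tuples for which this
modulus is $1$. Its elements are {\em relations}. A point $\beta\in D$
determines $b_0,\ldots,b_k\in B$ and a value $R_\beta$, whose $j$-th projection
we denote by $M^j_\beta$. For an ergodic extension $\pi:C\ra B$, $R^\pi$ is $R$
regarded as a random set on $C^*$ by means of $\pi$, and $c_0,\ldots,c_k$ are the
coordinates given by $C^{[0]},\ldots,C^{[k]}$.
\end{ntt}
A tuple is in $R_\beta$ exactly when $\prod\chi_{\xi_j}^{[j]}$ is constant on the
fibre over $\beta$. So $R_\beta$ is a subgroup of $\prod M_{b_j}$, and
$R_{T^n\beta}=T^nR_\beta$. By Lemma \ref{L:basic}(2) a relation with a zero
coordinate is zero. Thus a relation is determined by any one coordinate.

Replacing $(K,B)$ by $(K\times_BC,C)$, with $C$ ergodic, preserves all our
assumptions and does not change $R$. So we may assume that every $t\in\Sigma$ is
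an eigenvalue of $B$. By the construction used for sated pairs, we may also
assume that no further ergodic extension increases
$\|E(g\mid B^{[i]}\vee B^{[j]})\|_2$, for any $i\ne j$ and any bounded function
$g$ of $R$. Then for every ergodic $\pi:C\ra B$ and $i\ne j$:
\begin{itemize}
\item[$(\star)$] Given $\pi c_i$, $\pi c_j$ and $R^\pi$, the points $c_i,c_j$ are
independent, and are distributed according to the fibre measures of $C$.
\end{itemize}
Indeed, the second assumption lets us drop $R^\pi$ from the conditioning. By the
first, a function $f\in L^2(C)$ orthogonal to $L^2(B)$ has no spectral atom in
$\Sigma$. So $\int f^{[i]}g^{[j]}=0$ for all $g\in L^2(C)$, by (\ref{e:spec}).

\begin{lma}\label{L:square}
Let $C=D_\omega$ be a typical component, with the maps $\pi_s=b_s:C\ra B$. At
a.e. point of $C^*$ the following holds. If a row in $R^{\pi_s}$ and a column in
$R_{c_j}$ have the same entry at position $(s,j)$, then they extend to a matrix
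$(\xi_{ti})$ whose row $t$ lies in $R^{\pi_t}$ and whose column $i$ lies in
$R_{c_i}$, for all $t,i$.
\end{lma}
\pf
We work in the derived pair $(Y,C)$, and write $\chi_{t,\xi}$ for $\chi_\xi$ in
the $t$-th copy of $K$. Fix a tuple $(\eta_t)$. Over the set of $c$ with
$(\eta_t)\in R_c$ we have
$\chi_{s,\eta_s}=g\prod_{t\ne s}\bar\chi_{t,\eta_t}$, where $g$ is a function on
$C$ of modulus $1$. By (\ref{e:product}), wherever $(\eta_t)\in R_{c_j}$,
\begin{equation}\label{e:square}
 P_j\chi_{s,\eta_s}=g^{[j]}\prod_{t\ne s}\overline{P_j\chi_{t,\eta_t}} .
\end{equation}
On a fibre of $\hat Y$, expand $P_j\chi_{t,\eta_t}$ in products of characters. By
Lemma \ref{L:01} it is zero unless $R^{\pi_t}$ contains a row $(\xi_{ti})_i$ with
$\xi_{tj}=\eta_t$. In that case it is a unimodular multiple of
$\prod_{i\ne j}\bar\chi_{t,\xi_{ti}}^{[i]}$. Row $s$ exists, so by
(\ref{e:square}) all rows exist, and
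$\prod_{i\ne j}(\prod_t\chi_{t,\xi_{ti}})^{[i]}$ is constant on the fibre. Its $k$
factors are independent, so each is constant. This says that column $i$ lies in
$R_{c_i}$.
\epf

Since the pair is bad, $E_{B^*}\prod\chi_{\xi_j}^{[j]}\ne0$ for some nonzero tuple
$(\xi_j)$, which we now fix. The modulus of this function is the indicator of
the event $\Xi$ in $B^*$ given by the sets of $b$ for which
\begin{equation}\label{e:exact}
 \sum_{j=0}^kT^{-n_j}\xi_j=0\quad\text{in }M_b ,
\end{equation}
where $\xi_j$ is read in $M_{T^{n_j}b}$. We take $D$ to contain $\Xi$. On $\Xi$
the tuple $(\xi_j)$ is a relation.

\begin{ntt}\rm
Let $O\subset D$ have positive measure. An {\em $O$-chain} is a Markov chain
$\beta_1,\ldots,\beta_{2r}$ in which each term has the normalized measure of
$O$, and consecutive terms are relatively independent over $b_1$ and over $b_0$
alternately, starting with $b_1$. Its {\em ends} are $b_0(\beta_1)$ and
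$b_0(\beta_{2r})$.
\end{ntt}
The ends have a joint law which is absolutely continuous on $B\times B$. For
$O=D$ this law has the Markov operator $(Q^*Q)^r$, where $Q=m(T^{n_0-n_1})$ in the
weak sense. By (\ref{e:spec}), $Q$ kills the continuous spectrum. It multiplies
the eigenfunction with eigenvalue $t$ by a number of modulus at most
$\delta(t)$. So $(Q^*Q)^r$ is Hilbert--Schmidt. For general $O$, the law of the
chain is absolutely continuous with respect to that of the $D$-chain.

\begin{lma}\label{L:S}
There are nonempty sets $S_b\subset M_b\setminus\{0\}$, measurable in $b$, with
$T^nS_b=S_{T^nb}$, such that:
\begin{enumerate}
\item Almost surely, a relation with one coordinate in $S$ has all its
coordinates in $S$.
\item The invariant set $D_0=\{\beta:S_{b_j}\subset M^j_\beta\text{ for all }j\}$
has positive measure.
\item With positive probability, $\Xi$ holds and $\xi_j\in S_{b_j}$ for all $j$.
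\end{enumerate}
\end{lma}
\pf
Call $(b,\xi)$ {\em active} if $\xi\ne0$ and $\Pr(\xi\in M^i_\beta\mid b_i=b)>0$
for some $i$. The coordinates of a nonzero relation are a.s. active. As $B$ is
ergodic, $b_s$ is independent of the component $\omega$ of $\beta$. Put
\[
 u_s(\omega,b,\xi)=\Pr(\xi\in M^s_\beta\mid\omega,\ b_s=b).
\]
Take $C=D_\omega$ and $(\eta_i)\in R^{\pi_s}$. By Lemma \ref{L:square},
$\eta_i\in M^s_{c_i}$ if and only if $\eta_j\in M^s_{c_j}$. By $(\star)$ these two
events are conditionally independent. So their conditional probabilities are
equal, and are $0$ or $1$. Thus for a.e. $\omega$, the function $u_s(\omega,\cdot)$
takes only the values $0,1$ at active points, and takes the same value at all
coordinates of a relation.

Define $\sigma(b,\xi)=(u_s(\cdot,b,\xi))_s\in L^2(\Omega)^{k+1}$. This map is
invariant, and by Fubini's theorem it is a.s. constant along each relation. So
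$\sigma(\cdot,\xi_0)$ takes equal values at the two ends of a $\Xi$-chain. Their
law is absolutely continuous, and independent random variables can coincide
only at atoms. Hence there is a value $\sigma_0$ such that, with positive
probability, $\Xi$ holds and $\sigma(b_0,\xi_0)=\sigma_0$. Let $S$ be the set of
active points where $\sigma=\sigma_0$. Then 1 and 3 hold, and $S_b\ne\emptyset$
by ergodicity.

For a.e. $\beta$ and $\xi\in S_{b_s}$, the indicator of $\xi\in M^s_\beta$ is
$u_s(\omega,b_s,\xi)$, which does not depend on $\xi$. So $M^s_\beta$ contains
$S_{b_s}$ as soon as it meets it. Thus $D_0$ contains the event in 3.
\epf

Let $L_b$ be the subgroup generated by $S_b$. For $\beta\in D_0$, the first two
coordinates of the relations define an isomorphism
\[
 \theta_\beta:L_{b_0}\ra L_{b_1},
\]
which maps $S_{b_0}$ onto $S_{b_1}$ and commutes with the action.

\subsection{The action on the characters is abelian}

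\begin{pro}\label{P:abelian}
There are a countable abelian group $L$, a closed abelian subgroup
$G\subset\mathrm{Aut}(L)$, and measurable isomorphisms $\iota_b:L_b\ra L$, such
that the cocycle
\[
 \phi_n(b)=\iota_{T^nb}\,T^n\,\iota_b^{-1}
\]
takes values in $G$. Moreover there are an extension $p\mapsto(b,b')$ of
$B\times B$ and a measurable $G$-valued function $J$ on it, with
\begin{equation}\label{e:J}
 \phi_n(b')\phi_n(b)^{-1}=J(T^np)J(p)^{-1}.
\end{equation}
\end{pro}
\pf
A {\em path} $p$ consists of a $D_0$-chain and an independent $h\in\Z^d$, whose
law charges every point. The group acts on the chain and fixes $h$. The path
leads from $b=b_0(\beta_1)$ to $b'=T^hb_0(\beta_{2r})$, and defines
\[
 \theta_p=T^h\theta_{\beta_{2r}}^{-1}\cdots\theta_{\beta_2}^{-1}\theta_{\beta_1}
 :L_b\ra L_{b'} .
\]
The law of $(b,b')$ has an invariant density on $B\times B$. The set where it is
positive is also invariant under the action on $b'$ alone, so it has full
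measure. Dividing the measure on paths by this density, we make $b,b'$
independent.

A {\em triangle} consists of independent points $b,b',b^\circ$ and conditionally
independent paths $p$ from $b$ to $b'$, $q$ from $b$ to $b^\circ$, and $q'$ from
$b'$ to $b^\circ$. It defines
\[
 \kappa=\theta_{q'}\theta_p\theta_q^{-1}\in\mathrm{Aut}(L_{b^\circ}).
\]
We show that these automorphisms commute with each other.

Let $C$ be ergodic, with factor maps $\pi,\pi'$ to $B$. Call an equivariant family
of isomorphisms $\kappa_c:L_{\pi c}\ra L_{\pi'c}$ {\em natural} if it maps $S$ onto
$S$ and, a.e. on $C^*$, $\prod\kappa_{c_j}$ maps the relations of $R^\pi$ with
entries in $S$ onto those of $R^{\pi'}$. Naturality is preserved by composition,
inversion, and passage to an ergodic extension of $C$. The map $T^h$ is natural
from $\pi$ to $T^h\pi$. By Lemma \ref{L:square}, $\theta$ is natural from $\pi_0$
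to $\pi_1$ on a.e. component of $D_0$. Each $\beta_i$ occurring in a triangle has
an invariant law which is absolutely continuous on $D_0$. So it maps a.e. ergodic
component $C_\zeta$ of the system of triangles onto a typical component of $D_0$.
Hence $\kappa$ is natural on $C_\zeta$, with $\pi=\pi'=b^\circ$.

On $C_\zeta^*$ let $\theta$ be the isomorphism defined by $R^\pi$. It exists on an
invariant set of positive measure, and is determined by $\pi c_0$ and $R^\pi$.
Naturality gives
\[
 \kappa_{c_1}\theta=\theta\kappa_{c_0}.
\]
By $(\star)$ the two sides are conditionally independent. So $\kappa_c$ depends
only on $\pi c$; we write $\kappa=\kappa(\zeta,b^\circ)$. For a.e. $\zeta$ we then
have
\[
 \kappa(\zeta,b_1)\theta_\beta=\theta_\beta\kappa(\zeta,b_0)\ \text{ a.e. on }D_0,
 \qquad \kappa(\zeta,T^hb)T^h=T^h\kappa(\zeta,b).
\]
By Fubini's theorem, a.e. $\theta_p$ intertwines $\kappa(\zeta,b)$ with
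$\kappa(\zeta,b')$ for a.e. $\zeta$. Going around a second triangle, we find that
$\kappa(\zeta',b^\circ)$ commutes with $\kappa(\zeta,b^\circ)$ for a.e.
$(\zeta,\zeta',b^\circ)$. Here we used that $\zeta'$ and $b^\circ$ are
independent, as $B$ is ergodic.

Fix a typical $b^\circ$ and put $L=L_{b^\circ}$. We give sets of isomorphisms the
topology of pointwise convergence. Let $G$ be the closed group generated by the
support of the law of $\kappa$ given $b^\circ$. It is abelian. Choose $\iota_b$
measurably in the support of the law of $\theta_q$, where $q$ leads from $b$ to
$b^\circ$. By continuity, $J(p)=\iota_{b'}\theta_p\iota_b^{-1}$ lies in $G$ for
a.e. $p$. Replacing $h$ by $h+n$ preserves null sets of paths, and replaces $J(p)$
by $\phi_n(b')J(p)$. So $\phi_n$ takes values in $G$. Equivariance of $\theta_p$
gives $J(T^np)=\phi_n(b')J(p)\phi_n(b)^{-1}$, which is (\ref{e:J}).
\epf

\subsection{The contradiction}
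Apply $\iota_b$ to (\ref{e:exact}), on the event of Lemma \ref{L:S}(3). The
elements $\iota_{b_j}\xi_j$ are random variables on $B^*$ with countably many
values. So there are fixed nonzero $v_0,\ldots,v_k\in L$ with
\begin{equation}\label{e:rel}
 m\Bigl(\mu\Bigl\{b:\sum_{j=0}^k\phi_{n_j}(b)^{-1}v_j=0\Bigr\}\Bigr)>0 .
\end{equation}
Replace $L$ by the $G$-module generated by the $v_j$, $L_b$ by its preimage, and
$G$ by its image in the automorphisms of this module. An element of $G$ is now
determined by the images of the $v_j$, so $G$ is countable.

\begin{lma}\label{L:fg}
After changing $\iota_b$ and the $v_j$, we may assume that $\phi$ takes values in
a finitely generated subgroup $G_0$ of $G$.
\end{lma}
\pf
Choose a finitely generated subgroup $\Phi$ with $\Pr(J\in\Phi)>0.99$. By
(\ref{e:J}), for each $n$ we have $\phi_n(b)=\phi_n(b')$ modulo $\Phi$ with
probability above $0.98$. So $\phi_n$ lies in a single coset $t_n$ with
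probability above $0.98$. The cocycle identity gives $t_{n+n'}=t_nt_{n'}$. The
union $G_0$ of these cosets is therefore a finitely generated group, because
$\Z^d$ is.

Consider the skew product on $B\times G/G_0$, with counting measure on the second
factor. The ergodic averages of the indicator of $B\times\{G_0\}$ converge in
$L^2$ to an invariant $F\ge0$, with $\sum_gF(b,g)\le1$ and
$\int F(b,G_0)\,d\mu\ge0.98$. By ergodicity, $\{F>1/2\}$ is the graph of a function
on $B$. Lift it to $u:B\ra G$. Then $u(T^nb)^{-1}\phi_n(b)u(b)\in G_0$, and we
replace $\iota_b$ by $u(b)^{-1}\iota_b$. In (\ref{e:rel}), $v_j$ becomes
$u(T^{n_j}b)^{-1}v_j$, and we make it constant as before.
\epf

\begin{lma}\label{L:abs}
Let $\F$ be a finitely generated field and $\bar G\subset\F^\times$ a finitely
generated group. There are finitely many absolute values on $\F$ such that, for
each $c$, only finitely many $g\in\bar G$ satisfy $\bigl|\log|g|\bigr|\le c$ for
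all of them.
\end{lma}
\pf
The algebraic closure $\F_0$ of the prime field in $\F$ is finite or a number
field. Take a normal projective variety over $\F_0$ with function field $\F$.
Only finitely many prime divisors occur as zeros or poles of elements of
$\bar G$. Bounding the orders along them confines $g$ to finitely many cosets of
$\bar G\cap\F_0^\times$. If $\F_0$ is finite we are done. Otherwise
$\bar G\cap\F_0^\times$ consists of units outside a finite set of places, which we
take to include the archimedean ones. Only finitely many such units obey given
bounds at these places. Add one extension to $\F$ of each of them.
\epf

\noindent{\em Proof of Proposition \ref{P:mix}.}
The ring $\mathcal R=\Z[G_0]$ is Noetherian, and $L'=\sum\mathcal Rv_j$ is a
nonzero finitely generated module. Let $\mathfrak p$ be a minimal prime in its
support, and $\F$ the field of fractions of $\mathcal R/\mathfrak p$. Then
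$\mathfrak p$ is the annihilator of some $v\in L'$. Also $L'\otimes\F\ne0$, so there
is a nonzero $\mathcal R$-linear map $L'\ra\F$. Let $\alpha_j$ be the images of the
$v_j$; they are not all zero. Let $\bar G$ and $\psi_n$ be the images of $G_0$ and
$\phi_n$ in $\F^\times$. On the sets in (\ref{e:rel}),
\[
 \sum_{j=0}^k\alpha_j\,\psi_{n_j}(b)^{-1}=0 .
\]

Fix an absolute value on $\F$, and put $\tau_n=\log|\psi_n|$. In a vanishing sum of
$k+1$ terms, the two largest differ in size by a factor of at most $k$. Since
$\tau_{n_i}(b)-\tau_{n_j}(b)=\tau_{n_i-n_j}(T^{n_j}b)$, there are $i\ne j$ and
$c>0$ with
\[
 m\bigl(\mu\{|\tau_{n_i-n_j}|\le c\}\bigr)>0 .
\]
Let $U$ be the unitary representation of the skew product by $\tau$ on
$B\times\R$, and $u$ the indicator of $B\times[-c,c]$. Then
$m(\langle U^{n_i-n_j}u,u\rangle)>0$. By (\ref{e:spec}), $U$ has an eigenfunction
$F$, and $|F|^2$ is invariant and integrable. The least median $t(b)$ of the
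density $|F(b,\cdot)|^2$ satisfies $\tau_n(b)=t(T^nb)-t(b)$. In particular the
distributions of the $\tau_n$, $n\in\Z^d$, are tight.

This holds for every absolute value. By Lemma \ref{L:abs}, there is a finite
subset of $\bar G$ which contains $\psi_n(b)$ with probability above $1/2$, for all
$n$. By the mean ergodic theorem, the skew product by $\psi$ has a nonzero
invariant function $F\in L^2(B\times\bar G)$. The map
\[
 \xi(b,g)=\iota_b^{-1}(gv)\in M_b\setminus\{0\}
\]
is well defined and injective in $g$, as the annihilator of $v$ is $\mathfrak p$.
It is also equivariant. Hence
\[
 \sum_{g\in\bar G}F(b,g)\,\chi_{\xi(b,g)}(x)\,\overline{\chi_{\xi(b,g)}(x')}
\]
is a nonzero invariant function in $L^2(K\times_BK)$, orthogonal to $L^2(B)$. This
contradicts the weak mixing of $K\ra B$. So there is no bad pair, and the
induction is complete.
\epf

\end{document}
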